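# Sharp bounds on the rank of $p$-energy forms with applications to the martingale dimension of sub-Gaussian diffusions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a strongly local $p$-energy form on an $\alpha$-Ahlfors regular space that satisfies the Poincaré inequality and the capacity upper bound with exponent $\beta$. We show that its rank $n$, the largest number of functions with independent differentials, is at most $p\alpha/\beta$. For $p=2$, this says that the martingale dimension never exceeds the spectral dimension, with no assumption of self-similarity. We also determine all triples $(\alpha,\beta,n)$ that occur, both on general and on geodesic spaces. In particular, under two-sided sub-Gaussian heat kernel estimates with $\beta>2$, the martingale and spectral dimensions can agree only when both equal two.

## 1 Introduction

A diffusion on a fractal has three basic numerical invariants: the volume exponent $\alpha$, the walk dimension $\beta$, and the martingale dimension $d_{\mathrm m}$. The last one plays the role of the dimension of the cotangent space. Kusuoka [Kus89] found that $d_{\mathrm m}=1$ on the Sierpiński gaskets. Hino [Hin10] identified $d_{\mathrm m}$ with the maximal rank of the matrices of densities of energy measures. He then proved in [Hin13] that $d_{\mathrm m}$ is at most the spectral dimension $2\alpha/\beta$ for a class of self-similar sets that includes the generalized Sierpiński carpets. Under sub-Gaussian heat kernel estimates alone, even the finiteness of $d_{\mathrm m}$ is a recent theorem of Eriksson-Bique and Murugan [EM25]; see [EM26] for background.

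The possible pairs of exponents on geodesic spaces are given by $2\le\beta\le\alpha+1$. This is due to Barlow [Bar04] for graphs and to Murugan [Mur24] for diffusions. The corresponding existence problem for triples $(\alpha,\beta,d_{\mathrm m})$ was posed in [Mur24, Section 5.6].

The same questions arise for the $p$-energy forms constructed in [Kig23, MS23, Mur26] and elsewhere, for which Yang [Yan25] determined the possible pairs: $p\le\beta\le\alpha+p-1$. Kajino and Shimizu [KS24] supplied a first-order calculus for such forms. They showed that $p$-Clarkson's inequality produces signed measures $\Gamma\langle u;v\rangle$ that replace $|\nabla u|^{p-2}\langle\nabla u,\nabla v\rangle\,dx$.

The purpose of this paper is to use that calculus to solve the problem of triples for every $p\in(1,\infty)$. A *$p$-energy space of type $(\alpha,\beta)$* (Definition 2.1) is an $\alpha$-Ahlfors regular space with a strongly local $p$-energy form satisfying the Poincaré inequality and the capacity upper bound with exponent $\beta$. Its *rank* (Definition 2.3) equals $d_{\mathrm m}$ when $p=2$.

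**Theorem 1.1.** *Let $p\in(1,\infty)$ and $\alpha,\beta\in(0,\infty)$. Every $p$-energy space of type $(\alpha,\beta)$ has finite positive rank. Moreover, the following hold for $n\in\mathbb N$.*

(a) *There is a $p$-energy space of type $(\alpha,\beta)$ and rank $n$ if and only if $\beta\ge p$ and $n\le p\alpha/\beta$.*

(b) *There is a geodesic $p$-energy space of type $(\alpha,\beta)$ and rank $n$ if and only if*
$$\beta\ge p,\qquad n\le\min\Bigl\{\frac{p\alpha}{\beta},\ \alpha-\beta+p\Bigr\},\tag{1.1}$$
*and, in case $n=p\alpha/\beta$, at least one of $\beta=p$ and $n=p$ holds.*

For $n=1$, (1.1) reduces to the ranges of Barlow and Yang. When $\beta>p$, the second bound on $n$ is the stronger one exactly if $\alpha<\beta$, which is the regime of the $p$-resistance forms of [KS24].

For $p=2$ we obtain the following classification. We say that a strongly local regular Dirichlet form satisfies *two-sided sub-Gaussian estimates* if its heat kernel is bounded above and below by expressions of the form
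$$\frac{C}{m(B(x,t^{1/\beta}))}\exp\Bigl(-c\,\bigl(d(x,y)^\beta/t\bigr)^{1/(\beta-1)}\Bigr).$$

**Corollary 1.2.** *There is a diffusion with martingale dimension $d_{\mathrm m}$ on a complete $\alpha$-Ahlfors regular space that satisfies two-sided sub-Gaussian estimates with exponent $\beta$ if and only if $2\le\beta\le\alpha+1$ and one of the following holds:*

1. *$1\le d_{\mathrm m}<2\alpha/\beta$;*
2. *$\beta=2$ and $d_{\mathrm m}=\alpha$;*
3. *$\alpha=\beta$ and $d_{\mathrm m}=2$.*

*The inequality $d_{\mathrm m}\le2\alpha/\beta$ already follows from the upper estimate and the near-diagonal lower estimate.*

Thus Hino's inequality holds in general. Together with Barlow's inequalities it describes all triples, with one exception: $d_{\mathrm m}=2\alpha/\beta\ge3$ is impossible when $\beta>2$. Examples with $\alpha=\beta>2$ and $d_{\mathrm m}=2$ appeared in [Mur19].

Let us describe the proofs. As in [Hin13], we blow up a map $F\colon X\to\mathbb R^n$ of full rank and bound the density of the image of its energy measure. Hino obtains an exactly harmonic map by using self-similarity and linearity. Having neither, we use the measures $\Gamma\langle u;v\rangle$ to build $n$ derivations dual to $F$. These are almost divergence-free on suitable small balls, by a weak convergence argument in the spirit of Cheeger's asymptotic harmonicity [Che99].

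This gives an almost monotonicity formula for the density. For $n>p$ we control its boundary terms by an iteration of De Giorgi type, using the cutoff Sobolev inequality proved by Eriksson-Bique [EB26]. The case of equality is excluded by a chaining argument related to the singularity theorem of [KM20]. Most of our examples come from weighted Laakso spaces [Laa00] through a simultaneous change of metric and measure, as in [BM18].

This paper is organized as follows. Section 2 gives the definitions and constructs cutoff functions. Section 3 carries out the blow-up, and Section 4 proves the bounds on the rank. Section 5 constructs the examples and completes the proofs.

**Notation 1.3.** We fix $p\in(1,\infty)$ and put $p'=p/(p-1)$. Balls are open, $\lambda B$ is the concentric dilate of $B$, and $f_B$ is the $m$-average of $f$ on $B$. A $\delta$-net is a maximal $\delta$-separated set. The constants $C,c$, and those implicit in $\lesssim$ and $\asymp$, may change from line to line.

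## 2 $p$-Energy spaces and cutoff functions

### 2.1 Definitions

**Definition 2.1.** Let $(X,d)$ be a complete metric space with at least two points. Let $m$ be a Borel measure with $m(B(x,r))\asymp r^\alpha$ for $0<r<2\operatorname{diam}X$. Let $\mathcal F\subseteq L^p(X,m)$ be a linear subspace, and let $\Gamma\langle f\rangle$, $f\in\mathcal F$, be finite Borel measures. Put $\mathcal E(f)=\Gamma\langle f\rangle(X)$ and $\mathcal D=\mathcal F\cap C_c(X)$. These data form a *$p$-energy space of type $(\alpha,\beta)$* if the following hold.

- **(E1)** $\mathcal F$ is a Banach space under $(\|f\|_p^p+\mathcal E(f))^{1/p}$, and $\mathcal D$ is dense in $\mathcal F$ and in $C_c(X)$.
- **(E2)** For each Borel set $E$, $\Gamma\langle\cdot\rangle(E)^{1/p}$ is a seminorm satisfying $p$-Clarkson's inequality.
- **(E3)** If $g\colon\mathbb R\to\mathbb R$ is $1$-Lipschitz and $g(0)=0$, then $g(f)\in\mathcal F$ and $\Gamma\langle g(f)\rangle\le\Gamma\langle f\rangle$. If $f$ is constant on an open set $U$, then $\Gamma\langle f\rangle(U)=0$.
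- **(E4)** If $u,v_1,\dots,v_l\in\mathcal D$, $\Psi\in C^1(\mathbb R^l)$ and $\Psi(0)=0$, then $\Psi(v)\in\mathcal D$ and
$$d\Gamma\langle u;\Psi(v)\rangle=\sum_i\partial_i\Psi(v)\,d\Gamma\langle u;v_i\rangle,\qquad\text{where }\ \Gamma\langle u;v\rangle=\tfrac1p\tfrac{d}{dt}\Gamma\langle u+tv\rangle\big|_{t=0}.$$
- **(PI)** For some $\Lambda_1\ge1$, every ball $B$ of radius $r$ and every $f\in\mathcal F$ satisfy $\int_B|f-f_B|^p\,dm\le Cr^\beta\,\Gamma\langle f\rangle(\Lambda_1B)$.
- **(Cap)** For every ball $B$ of radius $r$ there is $\psi\in\mathcal D$ with $\mathbf 1_B\le\psi\le\mathbf 1_{2B}$ and $\mathcal E(\psi)\le Cr^{\alpha-\beta}$.

**Remark 2.2.** By (E2) and [KS24, Theorems 4.5, 4.6 and Proposition 4.8], $\Gamma\langle u;v\rangle$ is a signed measure and is linear in $v$. For Borel functions $g,h\ge0$ it satisfies
$$\int gh\,d|\Gamma\langle u;v\rangle|\le\Bigl(\int g^{p'}d\Gamma\langle u\rangle\Bigr)^{1/p'}\Bigl(\int h^p\,d\Gamma\langle v\rangle\Bigr)^{1/p}.\tag{2.1}$$
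By [KS24, Lemma 3.17 and Proposition 4.10], a sequence of bounded energy that converges in $L^p$ converges weakly in $\mathcal F$, and each $\Gamma\langle\cdot\rangle(E)$ is lower semicontinuous along it. Hence we have a regular local $p$-Dirichlet space in the sense of [EB26].

Conditions (E1)–(E4) hold for every strongly local regular Dirichlet form. For self-similar $p$-energy forms, (E4) is [KS24, Theorem 5.12].

We put $\Gamma\langle f+a\rangle=\Gamma\langle f\rangle$ for constants $a$. Taking $u=\Psi(v)$ in (E4) and using (2.1), we get
$$\Gamma\langle\Psi(v)\rangle(E)^{1/p}\le\sum_i\Bigl(\int_E|\partial_i\Psi(v)|^p\,d\Gamma\langle v_i\rangle\Bigr)^{1/p}.\tag{2.2}$$

The next definition is a form of the $p$-independence used in [EM25].

**Definition 2.3.** Let $F=(f_1,\dots,f_n)\in\mathcal F^n$ and $\nu=\sum_j\Gamma\langle f_j\rangle$. We call $F$ *independent* on a Borel set $A$ if $\nu(A)>0$ and, for some $c>0$,
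$$\Gamma\langle\lambda\cdot F\rangle(E)\ge c|\lambda|^p\nu(E)\qquad\text{for all }\lambda\in\mathbb R^n\text{ and all Borel }E\subseteq A.$$
The *rank* is the supremum of those $n$ for which such $F$ and $A$ exist.

For $p=2$ this is the index of the Dirichlet form, which equals $d_{\mathrm m}$ by [Hin10]. The rank is positive because (PI) implies $\mathcal E\not\equiv0$.

### 2.2 Cutoff functions

From now until the end of Section 4, we fix a $p$-energy space of type $(\alpha,\beta)$.

**Theorem 2.4** ([EB26, Theorem 1.4]). *After enlarging $\Lambda_1$, the following holds. For every ball $B$ there is $\psi_B\in\mathcal F$, equal to $1$ on $B$ and to $0$ on $X\setminus2B$, such that*
$$\int_{2B}|f-f_B|^p\,d\Gamma\langle\psi_B\rangle\le C\,\Gamma\langle f\rangle(\Lambda_1B)\qquad\text{for all }f\in\mathcal D.$$

As usual, the values of $\psi_B$ are understood quasi-everywhere, so $\Gamma\langle\psi_B\rangle$ is carried by $2B\setminus B$. By truncation we may assume $0\le\psi_B\le1$. Taking for $f$ the function given by (Cap) for $\frac12B$ shows that $\mathcal E(\psi_B)\lesssim r^{\alpha-\beta}$.

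**Lemma 2.5.** *Let $V$ be a $\delta$-net, and let $\psi_v\in\mathcal D$ satisfy $\mathbf 1_{B(v,\delta)}\le\psi_v\le\mathbf 1_{B(v,8\delta)}$ for $v\in V$. For finitely supported $a\colon V\to\mathbb R$, put $Ia=\sum_va(v)\psi_v\big/\sum_v\psi_v$. Then $Ia\in\mathcal D$ and*
$$\Gamma\langle Ia\rangle\le C\sum_v\Bigl(\operatorname*{osc}_{V\cap B(v,17\delta)}a\Bigr)^p\,\Gamma\langle\psi_v\rangle .$$
*Moreover, $\beta\ge p$.*

*Proof.* Since $\sum_v\psi_v\ge1$, we can write $Ia$ as a $C^1$ function of finitely many $\psi_v$, with partial derivatives $(a(v)-Ia)/\sum_{v'}\psi_{v'}$. Apply (2.2) on sets of diameter at most $\delta$, each of which meets boundedly many supports. This gives the estimate.

Now take $\psi_v$ from (Cap) and $a=g|_V$, where $g$ is a nonconstant Lipschitz function with compact support. Then $\mathcal E(Ia)\lesssim\delta^{p-\beta}$, and $Ia\to g$ uniformly as $\delta\to0$. If $\beta<p$, this contradicts (PI). ∎

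**Lemma 2.6.** *There is $C_1$ with the following property. Let $f\in\mathcal D+\mathbb R$, $B=B(x,s)$ and $B'=B(x,s+w)$. Suppose that $\delta>0$ satisfies*
$$C_1\,m(B'\cap\{f\ne0\})\le\delta^\alpha,\qquad C_1\delta\le w\le\operatorname{diam}X.$$
*Then the following hold.*

(a) $\int_B|f|^p\,dm\le C\delta^\beta\,\Gamma\langle f\rangle(B')$.

(b) *For each $\varepsilon>0$ there is $\eta\in\mathcal D$ with $\mathbf 1_B\le\eta\le\mathbf 1_{B'}$, $\mathcal E(\eta)\le C\delta^{-\beta}m(B')$ and*
$$\int|f|^p\,d\Gamma\langle\eta\rangle\le C(\delta/w)^p\,\Gamma\langle f\rangle(B')+\varepsilon .$$

*Proof.* Let $V$ be a $\delta$-net and put $B_v=B(v,2\delta)$. Suppose that $C_1$ is large and $d(x,v)<s+3w/4$. Then $4\Lambda_1B_v\subseteq B'$, and $f$ vanishes on at least half of $B_v$. By (PI) and Theorem 2.4,
$$\int_{B_v}|f|^p\,dm\lesssim\delta^\beta\,\Gamma\langle f\rangle(\Lambda_1B_v),\qquad \int|f|^p\,d\Gamma\langle\psi_{B_v}\rangle\lesssim\Gamma\langle f\rangle(\Lambda_1B_v).$$
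Summing the first inequality over $v$ gives (a).

For (b), we first replace $\psi_{B_v}$ by a continuous function. Let $\theta_-$ and $\theta_+$ be given by (Cap) for $\frac12B_v$ and $2B_v$. If $g_i\in\mathcal D$ converge to $\psi_{B_v}$ in $\mathcal F$, then $(g_i\wedge\theta_+)\vee\theta_-$ converge weakly to $\psi_{B_v}$. By Mazur's lemma, $\psi_{B_v}$ is a norm limit of functions $\psi_v$ as in Lemma 2.5.

Choose such $\psi_v$ close enough to $\psi_{B_v}$, and put $\eta=Ia$ with
$$a(v)=\bigl(4(s+w/2-d(x,v))/w\bigr)^+\wedge1.$$
The local oscillations of $a$ are at most $C\delta/w$, and they vanish unless $d(x,v)<s+3w/4$. Since $f$ is bounded, Lemma 2.5 gives (b). ∎

## 3 Blow-up of an independent tuple

Throughout this section and the next, we assume that the rank is at least $n$, and we fix $F$, $\nu$ and $A$ as in Definition 2.3. Constants may depend on this choice.

We may assume $F\in\mathcal D^n$. Indeed, fix a small $\varepsilon>0$ and take $F'\in\mathcal D^n$ sufficiently close to $F$. By the Hahn decomposition, $\sum_j\Gamma\langle f_j-f_j'\rangle\le\varepsilon\nu$ on a subset of $A$ of positive $\nu$-measure. By (E2), $F'$ is independent on that subset.

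### 3.1 A dual frame

**Lemma 3.1.** *After replacing $A$ by a compact subset of positive $\nu$-measure, there are linear maps $V_1,\dots,V_n\colon\mathcal F\to L^p(X,\nu)$ such that $V_k\varphi=0$ off $A$ and*
$$|V_k\varphi|^p\,\nu\le C\,\Gamma\langle\varphi\rangle,\qquad V_kf_j=\delta_{kj}\mathbf 1_A,\qquad V_k\Psi(v)=\sum_i\partial_i\Psi(v)V_kv_i$$
*for all $\Psi$ and $v$ as in* (E4).

*Proof.* For $\lambda\in\mathbb Q^n$ we have $\Gamma\langle\lambda\cdot F\rangle\le C|\lambda|^p\nu$. By (2.1), the density $D_\lambda\varphi=d\Gamma\langle\lambda\cdot F;\varphi\rangle/d\nu$ exists and satisfies
$$|D_\lambda\varphi|^p\,\nu\le C|\lambda|^{p(p-1)}\Gamma\langle\varphi\rangle .$$
Put $z_\lambda=(D_\lambda f_j)_{j=1}^n$. Almost everywhere on $A$, we have $|z_\lambda|\le C|\lambda|^{p-1}$ and $\lambda\cdot z_\lambda\ge c|\lambda|^p$ for all $\lambda\in\mathbb Q^n$.

These vectors span $\mathbb R^n$. If a unit vector $e$ were orthogonal to all of them, then $\lambda\cdot z_\lambda=(\lambda-e)\cdot z_\lambda$ would tend to $0$ as $\lambda\to e$.

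Hence there are $\lambda^1,\dots,\lambda^n\in\mathbb Q^n$ for which the matrix $(D_{\lambda^i}f_j)_{i,j}$ has a bounded inverse $(b_{ki})$ on a compact subset of $A$ of positive measure. Rename this subset $A$, and put $V_k=\mathbf 1_A\sum_ib_{ki}D_{\lambda^i}$. ∎

### 3.2 Selection of balls

Fix a small $\kappa\in(0,1/2)$, depending only on the Ahlfors regularity of $m$. Define the *spread* of $F$ on a ball $B$ by
$$\ell(B)=\min\bigl\{R\ge0\bigm| m(B\cap\{|F-y|>R\})\le\kappa\,m(B)\text{ for some }y\in\mathbb R^n\bigr\},$$
and let $y(B)$ be a point realizing the minimum. If $B$ has radius $r$, then (PI) and Chebyshev's inequality give
$$\ell(B)^p\lesssim r^{\beta-\alpha}\nu(\Lambda_1B).\tag{3.1}$$
Suppose that $B,B'$ have radius $r$ and centers at distance at most $r/2$. Then $m(B\cap B')>\kappa(m(B)+m(B'))$ because $\kappa$ is small, and therefore
$$|y(B)-y(B')|\le\ell(B)+\ell(B').\tag{3.2}$$

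To *normalize* a ball $B$ of radius $r$ with $\ell(B)>0$, we replace $d,m,\Gamma,F$ by $d/r$, $r^{-\alpha}m$, $r^{\beta-\alpha}\Gamma$, $F/\ell(B)$, and we rescale $\nu$ and $V_k$ accordingly. This preserves all the constants above. Afterwards $B$ has radius $1$ and spread $1$. Put $\Lambda=100\Lambda_1$.

**Proposition 3.2.** *There is a sequence of balls $B_0$, with radii tending to $0$, for which the following holds after normalization. We have $\nu(\Lambda B_0)\le C$. Moreover, there are numbers $\varepsilon\to0$ such that*
$$\Bigl|\int\eta^p(\operatorname{div}Z)(F)\,d\nu\Bigr|\le C\Bigl(\int\eta^p|Z(F)|^{p'}d\nu\Bigr)^{1/p'}\Gamma\langle\eta\rangle(\{Z(F)\ne0\})^{1/p}+\varepsilon\|Z\|_{C^1}(1+\mathcal E(\eta))^{1/p}\tag{3.3}$$
*for all $Z\in C_b^1(\mathbb R^n;\mathbb R^n)$ and all $\eta\in\mathcal D$ with $0\le\eta\le1$ and support in $\Lambda B_0$.*

*Proof.* For small $r$, take an $r/40$-net $V$. Put $B_v=B(v,r)$ and $V'=\{v\in V\mid d(v,A)\le r\}$. Define
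$$e_{v,k}=\sup\Bigl\{\int V_k\varphi\,d\nu\Bigm|\varphi\in\mathcal D,\ \operatorname{supp}\varphi\subseteq\Lambda B_v,\ \mathcal E(\varphi)\le1\Bigr\}\lesssim\nu(\Lambda B_v)^{1/p'}.$$
Bounded overlap and the compactness of $A$ give
$$\sum_{v\in V'}\nu(\Lambda B_v)\le C,\qquad\lim_{r\to0}\sum_{v\in V'}\nu(\Lambda B_v\setminus A)=0.\tag{3.4}$$

We claim that, for each $k$,
$$\lim_{r\to0}\sum_{v\in V'}e_{v,k}^{p'}=0.\tag{3.5}$$
Split $V'$ into boundedly many families in each of which the balls $\Lambda B_v$ are disjoint. Let $S_r\le C$ be the sum over one such family. Choose admissible $\varphi_v$ with $\int V_k\varphi_v\,d\nu\ge e_{v,k}/2$, and put $\varphi^r=\sum_ve_{v,k}^{p'-1}\varphi_v$, summing over the family. Then
$$\mathcal E(\varphi^r)\le S_r,\qquad\int V_k\varphi^r\,d\nu\ge S_r/2.$$
Applying (PI) to $\varphi_v$ on a large fixed dilate of $\Lambda B_v$ gives $\|\varphi^r\|_p^p\lesssim r^\beta S_r$. Thus $\varphi^r\to0$ weakly in $\mathcal F$, and so $S_r\to0$. This proves (3.5).

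Next put $F^r=Ia$, where $a(v)=y(B_v)$ and the functions $\psi_v$ are given by (Cap). Then $F^r\to F$ uniformly, with uniformly bounded supports. By Lemma 2.5, (3.2) and (3.1), the components of $F^r$ have bounded energy. Lower semicontinuity, Lemma 2.5 and (3.2) now yield
$$0<\nu(A)\lesssim\liminf_{r\to0}\sum_{v\in V'}r^{\alpha-\beta}\ell(B_v)^p.\tag{3.6}$$

By (3.4)–(3.6), for every $\varepsilon'>0$ and all sufficiently small $r$ there is $v\in V'$ with $\ell(B_v)>0$ and
$$\nu(\Lambda B_v)+\frac1{\varepsilon'}\Bigl(\nu(\Lambda B_v\setminus A)+\sum_ke_{v,k}^{p'}\Bigr)\le Cr^{\alpha-\beta}\ell(B_v)^p.$$
Normalize $B_0=B_v$, so that the right-hand side becomes $C$. By Lemma 3.1,
$$\sum_kV_k\bigl(\eta^pZ_k(F)\bigr)=\mathbf 1_A\,\eta^p(\operatorname{div}Z)(F)+p\,\eta^{p-1}\sum_kZ_k(F)V_k\eta .$$
By (2.2), $\mathcal E(\eta^pZ_k(F))\lesssim\|Z\|_{C^1}^p(1+\mathcal E(\eta))$. Integrate the identity against $\nu$, apply Hölder's inequality to its last term, and let $\varepsilon'\to0$. This gives (3.3). ∎

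## 4 Upper bounds on the rank

In this section we work along the normalized sequence of Proposition 3.2, and $o(1)$ refers to that sequence. Constants do not depend on the member of the sequence.

Fix a smooth radial function $\chi\colon\mathbb R^n\to[0,1]$ that equals $1$ for $|z|\le1/2$ and $0$ for $|z|\ge1$. Given $y\in\mathbb R^n$, put
$$\chi_R(z)=R^{-n}\chi\bigl((z-y)/R\bigr),\qquad E_R=\{|F-y|<R\}.$$
The function $\chi_{R/2}-\chi_R$ is radial about $y$ and has integral zero. It is therefore the divergence of a smooth radial field $Z$ that vanishes for $|z-y|\ge R$ and satisfies $|Z|\lesssim R^{1-n}$. Hence (3.3) gives the almost monotonicity formula
$$\int\eta^p\chi_{R/2}(F)\,d\nu\le\int\eta^p\chi_R(F)\,d\nu+CR^{1-n}\Bigl(\int_{E_R}\eta^p\,d\nu\Bigr)^{1/p'}\Gamma\langle\eta\rangle(E_R)^{1/p}+o(1).\tag{4.1}$$
The error is uniform in $y$, provided that $R$ is bounded below and $\mathcal E(\eta)$ is bounded above.

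### 4.1 The case $n\le p$

**Proposition 4.1.** *Suppose that $n\le p$ and $\alpha<\beta$. Then $n\beta\le p\alpha$. If $X$ is geodesic, then $n\le\alpha-\beta+p$.*

*Proof.* Take $\eta$ from (Cap) for the ball $2\Lambda_1B_0$, and put
$$M_j=1+\max_{-1\le i\le j}\int\eta^p\chi_{2^{-i}}(F)\,d\nu .$$
Then $M_0\le C$. By (4.1),
$$M_{j+1}\le M_j+C2^{-j(1-n/p)}M_j^{1/p'}+o(1).$$
Since $n\le p$, it follows that $M_j^{1/p}\le C(1+j)+o(1)$. Fix $n'\in(0,n)$. Uniformly in $y$ and $R\ge0$, we obtain
$$\nu\bigl(2\Lambda_1B_0\cap\{|F-y|\le R\}\bigr)\le CR^{n'}+o(1).\tag{4.2}$$

Since $\alpha<\beta$, summing (PI) over dyadically shrinking balls gives
$$\bigl(\operatorname{diam}F(B(x,\rho))\bigr)^p\lesssim\rho^{\beta-\alpha}\nu(B(x,2\Lambda_1\rho)).$$
Let $\omega(\rho)$ be the upper limit, along the sequence, of $\sup_{x\in\Lambda_1B_0}\operatorname{diam}F(B(x,\rho))$. Then $\omega(1)\le C$, and (4.2) yields
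$$\omega(\rho)^p\lesssim\rho^{\beta-\alpha}\,\omega(2\Lambda_1\rho)^{n'}\qquad\text{whenever }2\Lambda_1\rho\le1.$$
Because $n'<p$, induction over the radii $(2\Lambda_1)^{-j}$ gives
$$\omega(\rho)\lesssim\rho^s,\qquad s=\frac{\beta-\alpha}{p-n'} .$$

By (3.1), $\nu(\Lambda_1B_0)\ge c$. Covering $\Lambda_1B_0$ by $C\rho^{-\alpha}$ balls of radius $\rho$ and using (4.2), we find $c\le C\rho^{sn'-\alpha}$. Thus $sn'\le\alpha$, that is, $n'\beta\le p\alpha$.

If $X$ is geodesic, each point of $B_0$ is joined to the center by $C/\rho$ steps of length less than $\rho$ inside $B_0$. Hence $1=\ell(B_0)\lesssim\rho^{s-1}$, so $s\le1$, that is, $n'\le\alpha-\beta+p$. Finally, let $n'\uparrow n$. ∎

### 4.2 The case $n>p$

Throughout this subsection, we assume $n>p$. Put $\theta=\beta/\alpha$ if $\beta<\alpha$, and otherwise let $\theta\in(0,1)$ be arbitrary. Define
$$\gamma=\frac{n-p}{1-\theta}.$$
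The following non-concentration estimate is the main step of the paper.

**Proposition 4.2.** *There is $C$ such that, for all $r_*,\tau\in(0,1)$, all sufficiently late members of the sequence have the following property. If $B=B(x,t)$ with $x\in5B_0$ and $r_*\le t\le1$, then*
$$m\bigl(6B\cap\{|F-y|\le R\}\bigr)\le C\Bigl(\frac R{\ell(B)}\Bigr)^{\gamma}t^\alpha\qquad\text{for all }y\in\mathbb R^n,\ R\ge\tau .$$

*Proof.* We may assume $\ell(B)>R$. By (3.1), $\ell(B)$ is also bounded above in terms of $r_*$. We can therefore normalize $B$, and (3.3) remains valid with the same $C$ and with errors that still tend to zero uniformly. It suffices to prove $m(6B\cap E_R)\lesssim R^\gamma$ for $\tau_1\le R\le2$, where $\tau_1>0$ depends on $r_*$ and $\tau$.

*Step 1: a starting scale.* We show that for each $a>0$ there is $c(a)>0$ such that, on late members, some $R_0\in[c(a),1]$ satisfies
$$m(8B\cap E_{4R_0})\le a,\qquad R_0^{-p}\,\nu(8B\cap E_{4R_0})\le a.\tag{4.3}$$

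Let $L$ be a large integer. Put $W(z)=|z-y|^2+2^{-4L}$ and $Z(z)=(z-y)W(z)^{-p/2}$. Then
$$\operatorname{div}Z\ge(n-p)W^{-p/2},\qquad|Z|^{p'}\le W^{-p/2}.$$
Apply (3.3) with $\eta$ given by (Cap) for $8\Lambda_1B$. On late members we get the Hardy-type inequality
$$\int_{8\Lambda_1B}W(F)^{-p/2}\,d\nu\le C,\tag{4.4}$$
where $C$ does not depend on $L$. In particular,
$$\sum_{i=L}^{2L}2^{ip}\,\nu(8B\cap E_{2^{-i}})\le C .$$

Put $u=\log W(F)$. By (2.2), (4.4) and (PI), $\int_{8B}|u-u_{8B}|^p\,dm\le C$. Since $\ell(B)=1$, we have $|F-y|>1/2$ on more than a fraction $\kappa$ of $B$. Hence $u_{8B}\ge-C$, and Chebyshev's inequality gives $m(8B\cap E_{2^{-L}})\le CL^{-p}$. If $L$ is large in terms of $a$, then (4.3) holds with $4R_0=2^{-i}$ for some $i\in[L,2L]$.

*Step 2: bounded density.* Choose $w_j=c\,(j+1)^{-2}$ with $\sum_{j\ge0}w_j=1$, and put
$$R_j=2^{-j}R_0,\qquad U_j=B\Bigl(x,\,8-\sum_{0\le i<j}w_i\Bigr)\qquad(j\ge-2).$$
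Define
$$H_j=\int_{U_j}\chi_{R_j}(F)\,d\nu,\qquad\mu_j=m(U_j\cap E_{2R_j}),$$
$$M=aR_0^{p-n},\qquad a_j=R_j^{n-p}M=a\,2^{-j(n-p)}.$$
We claim that, for a sufficiently small fixed $a$,
$$H_j\le2M\quad\text{and}\quad\mu_j\le a_j\tag{4.5}$$
hold on late members for any prescribed finite range of $j\ge0$. By (4.3), we have $H_{-2},H_{-1},H_0\le M$ and $\mu_0\le a_0$. The constants in the following induction do not depend on $a$ or $j$.

Assume (4.5) up to $j$, and put $f=\chi((F-y)/(2R_j))$. Then $f=1$ on $E_{R_j}$ and $f=0$ off $E_{2R_j}$. Moreover,
$$\nu(U_j\cap E_{2R_j})\le R_{j-2}^nH_{j-2}\lesssim R_j^nM,\qquad\text{so that}\qquad\Gamma\langle f\rangle(U_j)\lesssim a_j.\tag{4.6}$$
Let $\delta_j=(C_1a_j)^{1/\alpha}$. Since $n>p$,
$$\sum_{j\ge0}\delta_j/w_j\lesssim a^{1/\alpha}.\tag{4.7}$$
For small $a$, Lemma 2.6 therefore applies to $f$ and $U_{j+1}\subseteq U_j$, with $\delta=\delta_j$. Part (a) gives $\mu_{j+1}\le C\delta_j^\beta a_j$, which is at most $a_{j+1}$ when $a$ is small. Part (b) gives $\eta$ with $\mathbf 1_{U_{j+1}}\le\eta\le\mathbf 1_{U_j}$, $\mathcal E(\eta)\lesssim\delta_j^{-\beta}$ and
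$$\Gamma\langle\eta\rangle(E_{R_j})\lesssim(\delta_j/w_j)^pR_j^{n-p}M .$$
Insert this estimate and (4.6) into (4.1). The powers of $R_j$ cancel, and we obtain
$$H_{j+1}\le H_j+C(\delta_j/w_j)M+o(1).$$
Sum these inequalities starting from $H_0\le M$. By (4.7), $H_{j+1}\le2M$ on late members if $a$ is small. This proves (4.5).

*Step 3: the sharp exponent.* Apply Lemma 2.6(a) once more, now with $\delta=(C_1\mu_j)^{1/\alpha}$, or with $\delta\downarrow0$ if $\mu_j=0$. By (4.6) and $\mu_j\le1$,
$$\mu_{j+1}\le C\mu_j^{\theta}\,2^{-j(n-p)} .$$
Since $\theta<1$ and $\theta\gamma+n-p=\gamma$, induction gives $\mu_j\le K2^{-j\gamma}$ for a sufficiently large constant $K$. As $6B\subseteq U_j$ and $R_0\ge c(a)$, the proposition follows. Only finitely many $j$ are needed to reach $\tau_1$, and $K$ does not depend on their number. ∎

**Proposition 4.3.** *We have $n\beta\le p\alpha$. If $X$ is geodesic and $n\beta=p\alpha$, then $\beta=p$.*

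*Proof.* Fix $r_*$. Let $x\in5B_0$, $d(x,x')\le5t$ and $r_*\le t'\le t\le1$, and put $B'=B(x',t')$. Proposition 4.2 with $y=y(B')$ and $R=\ell(B')+\tau$ gives
$$\ell(B')+\tau\ge c(t'/t)^{\alpha/\gamma}\ell(B(x,t)).$$
The case $B(x,t)=B_0$ shows that, for small $\tau$, all balls with center in $5B_0$ and radius in $[r_*,1]$ have spread at least $c\,r_*^{\alpha/\gamma}$. Decreasing $\tau$ further, we can absorb it. Thus, on late members,
$$\ell(B(x',t'))\ge c(t'/t)^{\alpha/\gamma}\ell(B(x,t)),\tag{4.8}$$
with $c$ independent of $r_*$.

Put $g(x,t)=t^{-\beta}\ell(B(x,t))^p$. By (3.1) and Fubini's theorem,
$$\int_{5B_0}g(x,t)\,m(dx)\le C\qquad(0<t\le1).\tag{4.9}$$
On the other hand, (4.8) gives $g(x,r_*)\ge c\,r_*^{p\alpha/\gamma-\beta}$ on $B_0$. Since $r_*$ is arbitrary, $\beta\gamma\le p\alpha$. This excludes $\beta\ge\alpha$, where $\gamma$ can be arbitrarily large. Hence $\gamma=\alpha(n-p)/(\alpha-\beta)$, and the inequality becomes $n\beta\le p\alpha$.

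Now suppose that $X$ is geodesic, $n\beta=p\alpha$ and $\beta>p$. Then $\alpha/\gamma=\beta/p$, so (4.8) reads
$$g(x',t')\ge c\,g(x,t).\tag{4.10}$$

We next find points where $g$ increases by a large factor. Let $\rho\le1/4$, $\rho t\ge r_*$ and $x\in5B_0$, and put
$$\omega=\sup_{x'\in B(x,t)}\ell(B(x',\rho t)).$$
Applying (3.2) along geodesics shows that all the points $y(B(x',\rho t))$ with $x'\in B(x,t)$ lie within $C\omega/\rho$ of $y_0=y(B(x,\rho t))$. A maximal disjoint family of these balls has total measure at least $ct^\alpha$. Hence $|F-y_0|\le C\omega/\rho$ on a subset of $B(x,2t)$ of measure at least $ct^\alpha$. Proposition 4.2, again with small $\tau$, gives $\omega\ge c\rho\,\ell(B(x,t))$. Therefore
$$g(x',\rho t)\ge c\,\rho^{p-\beta}g(x,t)\qquad\text{for some }x'\in B(x,t),\tag{4.11}$$
with $c$ independent of $\rho$.

Put
$$t_i=\rho^i,\qquad O_i=\Bigl(1+2\sum_{l<i}t_l\Bigr)B_0\subseteq4B_0,\qquad G_i=\max_{0\le l\le i}g(\cdot,t_l),\qquad S_i=\int_{O_i}G_i\,dm.$$
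By (4.9) and (4.10), $c\le S_i\le C$ as long as $t_i\ge r_*$.

Let $\{x_k\}$ be a $5t_i$-net of $O_i$. By (4.10), $G_i\asymp g(x_k,t_i)$ on $5B_0\cap B(x_k,5t_i)$. Choose $x_k'\in B(x_k,t_i)$ by (4.11). The balls $B(x_k',t_{i+1})$ are disjoint and lie in $O_{i+1}$. On the $k$-th of them, (4.10) and (4.11) give
$$G_{i+1}\ge c\rho^{p-\beta}g(x_k,t_i)\ge2G_i,$$
provided that $\rho$ is fixed sufficiently small. Consequently,
$$S_{i+1}\ge S_i+c\rho^\alpha\sum_kt_i^\alpha\, g(x_k,t_i)\ge(1+c\rho^\alpha)S_i .$$
For small $r_*$, this contradicts $S_i\le C$. ∎

## 5 Constructions of spaces with prescribed rank

All the examples in this section are compact and geodesic. We measure gradients in $\mathbb R^n$ by the $\ell^p$-norm, so (E2) is Clarkson's inequality for $L^p$.

### 5.1 Changes of metric and measure on Laakso-type spaces

Fix integers $n\ge1$ and $N\ge3$, and a bounded sequence of integers $J_k\ge0$. Let $\sigma_k$ be probability vectors on $A_k=\{0,\dots,J_k\}$ whose entries are bounded below by a positive constant. Put
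$$\Omega=[0,1]^n\times\prod_{k\ge1}A_k,\qquad\mu=dx\otimes\bigotimes_k\sigma_k,\qquad Z_k=N^{-k}\mathbb Z\setminus N^{-k+1}\mathbb Z .$$
Identify $(x,j)$ with $(x,j')$ if $x_1\in Z_k$ and the sequences $j,j'$ differ only in the $k$-th digit. Let $X$ be the quotient.

A *cell of level $k$* is a set $S=I\times[j_1\cdots j_k]$, where $I$ is a closed $N$-adic cube of side $N^{-k}$. Two cells of the same level are *adjacent* if they meet in $X$, and $S^*$ denotes the union of the cells adjacent to $S$. The sets $Z_k$ are disjoint, so the words of adjacent cells differ in at most one digit. Put $\operatorname{cap}(S)=N^{kp}\mu(S)$.

We consider two kinds of weights $t(S)$. In both, $c_*\in[1/N,1)$ is fixed.

- **(I)** $t(S)=\prod_{i\le k}c_{i,j_i}$, where $1/N=c_{i,0}\le c_{i,j}\le c_*$.
- **(II)** Here $n\ge2$, $N=3$ and all $J_k=0$. The unit cube has weight $1$. Passing to the central child multiplies the weight by $c_*$, and passing to any other child multiplies it by $1/3$.

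In both cases, adjacent cells have comparable values of $t$ and of $\mu$. In (II), the reason is that once the ancestors of two adjacent cubes have separated, no later ancestor is central.

**Proposition 5.1.** *Let $m$ be a measure on $\Omega$ that gives no mass to the grid hyperplanes. Suppose that*
$$m(S)\asymp t(S)^\alpha,\qquad\operatorname{cap}(S)\asymp t(S)^{\alpha-\beta}\tag{5.1}$$
*for all cells $S$. Then $X$ has the structure of a geodesic $p$-energy space of type $(\alpha,\beta)$ and rank $n$.*

*Proof. Step 1: the metric.* Let $d_0(x,y)$ be the infimum of $\sum_it(S_i)$ over finite chains of successively intersecting cells, of arbitrary levels, that join $x$ to $y$. For $x\ne y$, let $k$ be the last level at which they lie in adjacent cells, and let $S\ni x$ be a cell of level $k$. We claim that $d_0(x,y)\asymp t(S)$. The upper bound is clear.

For the lower bound, project a chain to the finite cube complex obtained by forgetting all digits after the $(k+1)$-st. Equip this complex with the $\ell^\infty$ length metric. Non-adjacent cells of level $k+1$ are at distance at least $N^{-k-1}$ in it. Follow the chain until it first reaches distance $N^{-k-1}$ from $x$.

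If one of the cells used so far has level at most $k$, its weight is at least $c\,t(S)$. Otherwise their side lengths sum to at least $N^{-k-1}$. Each ratio of the weight of a child to that of its parent is at least $1/N$. So each of these cells, if it has level $i$, has weight at least $cN^{k-i}t(S)$. The claim follows.

Define the *spine* of a cell to be $I\times\{j_1\cdots j_k00\cdots\}$ in case (I), and the union of the edges of $I$ in case (II). Along the spine, the weights decrease by exactly $1/N$ per level. Thus any two points of the spine of $S$ are joined by a curve of $d_0$-length at most $Ct(S)$.

The spines of adjacent cells meet. The spines of the children of $S$ have a connected union that contains the spine of $S$. Since $c_*<1$, summing over successive levels joins any point of $S$ to the spine of $S$ by a curve of length at most $Ct(S)$. Hence the length metric $d$ induced by $d_0$ is comparable to $d_0$, and $(X,d)$ is compact and geodesic.

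It follows from the claim that $B(x,c\,t(S))\subseteq S^*\subseteq B(x,Ct(S))$ for $x\in S$. By (5.1), $m$ is $\alpha$-Ahlfors regular.

*Step 2: the inequalities.* Let $\mathcal C$ consist of the functions on $X$ that depend on finitely many digits and are Lipschitz in the Euclidean variable. For $f\in\mathcal C$, put $\Gamma\langle f\rangle=\|\nabla f\|_{\ell^p}^p\,\mu$, and let $P_Sf$ be the $\mu$-average of $f$ on $S$.

Let $T_if$ be the average of $f$ over all digits after the $i$-th. This operation commutes with $\nabla$, and $T_if-T_{i-1}f$ vanishes where $x_1\in Z_i$. On a cell $S$ of level $k$, apply the one-dimensional Poincaré inequality at scale $N^{-i}$ to these differences for $i>k$. Apply the Euclidean Poincaré inequality to $T_kf$. Summing gives
$$\int_S|f-P_Sf|^p\,d\mu\lesssim N^{-kp}\,\Gamma\langle f\rangle(S).\tag{5.2}$$
We also have
$$|P_Sf-P_{S'}f|^p\lesssim\operatorname{cap}(S)^{-1}\Gamma\langle f\rangle(S^*)\qquad\text{for }S'\text{ adjacent to }S.\tag{5.3}$$
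To see this, first move to the cube of $S'$ without changing the word. Then change the word across a face, on which the two restrictions of $T_kf$ agree.

If $S'$ is a child of $S$, then (5.1) and (5.2) give $m(S')|P_{S'}f-P_Sf|^p\lesssim t(S)^\beta\Gamma\langle f\rangle(S)$. The weights decay geometrically, so Minkowski's inequality over the levels yields
$$\int_S|f-P_Sf|^p\,dm\lesssim t(S)^\beta\,\Gamma\langle f\rangle(S).\tag{5.4}$$
Now (5.3), (5.4) and Step 1 imply (PI) on $\mathcal C$.

On the cube complex of level $k$, the function $(1-N^k\operatorname{dist}(\cdot,S))^+$ equals $1$ on $S$, vanishes off $S^*$, and has energy at most $C\operatorname{cap}(S)$. Maxima of boundedly many such functions give (Cap).

*Step 3: the domain.* Let $M_kf$ equal the $m$-average of $f$ on each cell of level $k$. By (5.1), (5.2) and (5.4),
$$\|f-M_kf\|_{L^p(\mu)}^p\lesssim N^{-kp}\mathcal E(f).$$
Let $f_i\in\mathcal C$ be a Cauchy sequence for the norm in (E1), with limit $f$ in $L^p(m)$. By the last inequality, $f_i$ converges in $L^p(\mu)$ to $f^*=\lim_kM_kf$. Hence $\nabla f_i$ converges to the weak gradient of $f^*$ in the Euclidean variable.

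Thus the completion $\mathcal F$ of $\mathcal C$ embeds in $L^p(m)$, it is reflexive, and $\Gamma\langle f\rangle=\|\nabla f^*\|_{\ell^p}^p\,\mu$. We have $f^*=f$ on every open set on which $f$ is continuous. The class $\mathcal C$ separates points and is stable under Lipschitz functions of several variables. Conditions (E1), (E3) and (E4) therefore follow from the Stone–Weierstrass theorem, reflexivity and the Euclidean chain rule.

The rank is at most $n$ because gradients take values in $\mathbb R^n$. It is at least $n$ because the coordinate functions are independent. ∎

### 5.2 Trees of cubes

**Proposition 5.2.** *If $n<p$ and $\alpha>n$, then there is a geodesic $p$-energy space of type $(\alpha,\alpha+p-n)$ and rank $n$.*

*Proof.* Define $b\in(0,1)$ by $2^{n-\alpha}+b^\alpha=1$. Start with the cube $[0,1]^n$. To the center of each of its dyadic subcubes of side $s$, including the cube itself, attach a new cube of side $bs$ by one corner. Repeat this in every new cube, indefinitely. Call all these cubes *sheets*, and let $X$ be the completion of their union in the length metric.

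The space $X$ is compact and geodesic. It consists of $2^n$ copies of itself of ratio $1/2$ and one copy of ratio $b$. Let $m$ be the self-similar measure with the corresponding weights $2^{-\alpha}$ and $b^\alpha$.

Within one sheet, the points at which sheets of side at least $r$ are attached are $cr$-separated. They also lie at distance at least $cr$ from the corners. So a ball of radius $Cr$ meets boundedly many sheets of side at least $r$. It therefore meets boundedly many of the copies in a decomposition of $X$ into copies of size comparable to $r$. It follows that $m$ is $\alpha$-Ahlfors regular.

Let $\mathcal F$ consist of those $f\in C(X)$ that belong to $W^{1,p}$ on every sheet $Q$ and for which the measure
$$\Gamma\langle f\rangle=\sum_Q\mathbf 1_Q\|\nabla f\|_{\ell^p}^p\,dx$$
is finite.

A geodesic of length $r$ runs through one top sheet and at most two descending chains of sheets. In each chain, the second sheet has side at most $Cr$, and the subsequent sides decrease geometrically. Summing Morrey's inequality over these sheets gives
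$$|f(x)-f(y)|^p\lesssim d(x,y)^{p-n}\,\Gamma\langle f\rangle\bigl(B(x,Cd(x,y))\bigr).$$
This proves (PI) with $\beta=\alpha+p-n$, and it shows that $\mathcal F$ is complete.

For (Cap), let $\pi$ be the natural retraction onto the union of the initial cube and the sheets of side at least $\varepsilon r$. For a small fixed $\varepsilon$, it moves points by at most $r/4$. A piecewise linear function of $d(x,\pi(\cdot))$ is then a cutoff function for $B(x,r)\subseteq B(x,2r)$. Its gradient is at most $C/r$ and is supported on boundedly many sheets. So its energy is at most $Cr^{n-p}=Cr^{\alpha-\beta}$.

The remaining conditions are immediate from the Euclidean calculus. The coordinates of the initial cube, composed with the retraction onto it, show that the rank is $n$. ∎

### 5.3 Proofs of the main results

*Proof of Theorem 1.1.* We first prove necessity. Suppose that the rank is at least $n$. Lemma 2.5 gives $\beta\ge p$. There are three cases.

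- If $n>p$, Proposition 4.3 gives $n\le p\alpha/\beta$ and the assertion about equality. It follows that $\alpha-\beta\ge\beta(n-p)/p\ge n-p$.
- If $n\le p$ and $\alpha\ge\beta$, both bounds on $n$ are trivial, and $n=p\alpha/\beta$ forces $n=p$.
- If $n\le p$ and $\alpha<\beta$, Proposition 4.1 applies. When $X$ is geodesic and $\beta>p$, it gives $n\le\alpha-\beta+p<p\alpha/\beta$.

In particular, the rank is finite.

We turn to sufficiency in (b). For weights of kind (I), put
$$\sigma_k(j)=\frac{c_{k,j}^{\alpha-\beta}}{\sum_ic_{k,i}^{\alpha-\beta}},\qquad\xi_k=\frac{N^{p-n}}{\sum_ic_{k,i}^{\alpha-\beta}},\qquad\zeta_k=N^n\sum_ic_{k,i}^\alpha .$$
Let $m$ be the product of Lebesgue measure and the probability vectors $(N^nc_{k,j}^\alpha/\zeta_k)_j$. For a cell of level $k$,
$$m(S)=t(S)^\alpha\prod_{i\le k}\zeta_i^{-1},\qquad\operatorname{cap}(S)=t(S)^{\alpha-\beta}\prod_{i\le k}\xi_i .$$
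So (5.1) holds if both sequences of partial products stay bounded away from $0$ and $\infty$.

*Case 1: $\beta=p$ and $n\le\alpha$.* Take $N=3$ and all $c_{k,j}=1/N$. Then $\xi_k^{-1}=\zeta_k=(J_k+1)N^{n-\alpha}$. Choose $J_k=0$ if $\prod_{i<k}\zeta_i\ge1$, and $J_k=\lceil N^{\alpha-n}\rceil$ otherwise. Proposition 5.1 applies.

*Case 2: $\beta>p$, and both bounds on $n$ in (1.1) are strict.* Then $\alpha>n$. Put $J^*=\lfloor N^{\alpha-n}\rfloor-1$. For $J_k\in\{1,J^*\}$ and $1\le j\le J_k$, define
$$c_{k,j}=\Bigl(\frac{N^{-n}-N^{-\alpha}}{J_k}\Bigr)^{1/\alpha}.$$
For large $N$, these numbers lie in $[1/N,1)$, and $\zeta_k=1$. As $N\to\infty$,
$$\xi_k^{-1}\asymp\begin{cases}N^{n-p+\beta-\alpha}+N^{n\beta/\alpha-p}\to0&\text{if }J_k=1,\\ N^{\beta-p}\to\infty&\text{if }J_k=J^*.\end{cases}$$
Fix $N$ so large that $\xi_k>1$ for $J_k=1$ and $\xi_k<1$ for $J_k=J^*$. Choose $J_k=1$ if $\prod_{i<k}\xi_i\le1$, and $J_k=J^*$ otherwise. Proposition 5.1 applies.

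*Case 3: $\beta>p$, and one of the bounds on $n$ is an equality.* The conditions in (b) then force $n=\alpha-\beta+p\le p$, and so $\alpha>n$. If $n<p$, apply Proposition 5.2.

If $n=p$, then $n\ge2$ and $\alpha=\beta$. Use weights of kind (II), where $c_*\in(1/3,1)$ solves
$$(3^n-1)3^{-\alpha}+c_*^\alpha=1.$$
Let $m$ be the self-similar measure with $m(S)=t(S)^\alpha$. Since $\operatorname{cap}(S)=1$, Proposition 5.1 applies. This proves (b).

For sufficiency in (a), take the space of type $(p\alpha/\beta,p)$ and rank $n$ from Case 1, and replace $d$ by the metric $d^{p/\beta}$. The result has type $(\alpha,\beta)$ and the same rank. ∎

*Proof of Corollary 1.2.* By [EB26, Theorem 1.1], for a strongly local regular Dirichlet form with a doubling measure, (PI) and (Cap) together are equivalent to the sub-Gaussian upper estimate together with the near-diagonal lower estimate. Hence Theorem 1.1(a) gives the last assertion.

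By [Mur20], two-sided estimates imply that $d$ is bi-Lipschitz equivalent to a geodesic metric. Conversely, on a geodesic space the usual chaining argument upgrades the near-diagonal lower estimate to the full one. The classification is therefore Theorem 1.1(b) with $p=2$. Note that for $n\ge2$ and $\beta\ge2$, the bound $n\le2\alpha/\beta$ implies $n\le\alpha-\beta+2$. ∎
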